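# Asymptotic stability of harmonic maps on the hyperbolic plane under the Schrödinger maps evolution in the energy space

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study Schrödinger maps from $\mathbb H^2$ into a compact Kähler manifold near a harmonic map $Q$ of finite energy. The perturbation is only assumed to be small in the energy space $H^1$, which is the critical regularity, and neither $Q$ nor the perturbation has any symmetry. Every holomorphic $Q$ is shown to be Lyapunov stable, with a globally well-posed flow nearby. Under a linearized stability condition, which is automatic for nonpositively curved targets, it is asymptotically stable and the perturbation scatters. So is every harmonic map of small energy. An example with target $\mathbb{CP}^2$ shows that the linearized condition cannot be dropped.

## 1. Introduction

Let $(\mathcal N,J)$ be a compact Kähler manifold. The Schrödinger maps equation for $u:\mathbb R\times\mathbb H^2\to\mathcal N$ is
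$$\partial_tu=J(u)\tau(u),\qquad \tau(u)=D^j\partial_ju,\tag{1.1}$$
where $D$ is the pull-back connection. It conserves the energy $E(u)=\frac12\int|\nabla u|^2$, and harmonic maps are its stationary solutions. On $\mathbb H^2$ these are plentiful: every holomorphic map of the disc with finite area is a harmonic map of finite energy.

Lawrie, Lührmann, Oh and Shahshahani [LLOS, Theorem 1.7] proved that strongly linearly stable equivariant harmonic maps into $\mathbb S^2$ or $\mathbb H^2$ are asymptotically stable. Their perturbations are small in $H^{1+2\delta}$ together with one angular derivative. Li [Li1] treated non-equivariant harmonic maps, for perturbations small in $H^{2+2\delta}$. The purpose of this article is to reach the energy space $H^1$, with no angular regularity and no equivariance.

### 1.1. Main results

Embed $\mathcal N$ isometrically in a Euclidean space, and fix a smooth harmonic map $Q:\mathbb H^2\to\mathcal N$ of finite energy. Let $H^\sigma_Q$ be the set of maps $u$ into $\mathcal N$ with $u-Q\in H^\sigma$. The linearization of (1.1) at a solution $u$ is
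$$D_t\xi+J\mathcal H_u\xi=0,\qquad \mathcal H_u\xi=-D^jD_j\xi-R(\xi,\partial_ju)\partial^ju.\tag{1.2}$$
We write $U(t)=e^{-tJ\mathcal H_Q}$. Localization near $Q$ is measured by the weight
$$\omega(x)^2=\int\operatorname{sech}^2\!\big(\tfrac12d(x,y)\big)\,d\mu(y),\qquad d\mu=\frac{|\nabla Q|^2dy}{2E(Q)}.$$
If $Q$ is constant, $\mu$ is a unit point mass.

**Definition 1.1.** The map $Q$ is *weakly linearly stable* if $\langle\mathcal H_Q\xi,\xi\rangle\ge c\|\xi\|_{L^2}^2$ for some $c>0$. It is *strongly linearly stable* if
$$\langle\mathcal H_Q\xi,\xi\rangle\ge\tfrac14\|\xi\|_{L^2}^2+c\|\omega\xi\|_{L^2}^2$$
for some $c>0$. It has *local energy decay* if
$$\|\omega\xi\|_{L^2(I\times\mathbb H^2)}\le C\|\omega^{-1}(\partial_t+J\mathcal H_Q)\xi\|_{L^2(I\times\mathbb H^2)}$$
for all compact intervals $I$ and all $\xi\in C^1(I;H^\infty)$ vanishing at an endpoint of $I$.

The strong linearized stability condition of [LLOS] implies the one above; see Remark 3.3.

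**Theorem 1.2.** *Suppose that $Q$ is weakly linearly stable or has local energy decay. There is $\epsilon_0>0$ such that the following holds for $u_0\in H^1_Q$ with $\|u_0-Q\|_{H^1}<\epsilon_0$.*

1. ***Global well-posedness and stability.*** *If $u_0\in H_Q^\infty$, the classical solution is global. The solution map has a unique continuous extension to all such $u_0$, with values in $C(\mathbb R;H^1_Q)$ under locally uniform convergence, and*
$$\sup_t\|u(t)-Q\|_{H^1}\lesssim\|u_0-Q\|_{H^1}.$$

2. ***Asymptotic stability.*** *If $Q$ has local energy decay, then*
$$\|u-Q\|_{L^2_tW^{1,4}_x\cap L^4_tW^{1,4}_x}\lesssim\|u_0-Q\|_{H^1},$$
*and there are $H^1$ sections $\xi_\pm$ of $Q^*T\mathcal N$ with*
$$\|u(t)-Q-U(t)\xi_\pm\|_{H^1}\to0\qquad(t\to\pm\infty).$$
*Moreover $u(t)\to Q$ in $H^1_{\rm loc}$. If $u_0\in H^\sigma_Q$ with $1<\sigma\le5$, then $\sup_t\|u(t)-Q\|_{H^\sigma}\lesssim\|u_0-Q\|_{H^\sigma}$ and $\|u(t)-Q\|_{L^\infty}\to0$.*

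The next result verifies the hypotheses. Antiholomorphic maps are included by reversing the orientation of $\mathbb H^2$.

**Theorem 1.3.**

1. *$Q$ is weakly linearly stable if it is holomorphic. It is strongly linearly stable if $\mathcal N$ has nonpositive sectional curvature along its image.*
2. *$Q$ has local energy decay if it is holomorphic and strongly linearly stable.*
3. *$Q$ has local energy decay if $E(Q)$ is sufficiently small, depending only on $\mathcal N$.*

In the disc model, the equivariant harmonic maps into $\mathbb S^2=\mathbb{CP}^1$ are $Q_\lambda(z)=\lambda z$. Theorem 1.2(1) applies to all of them, including those whose linearized operator has an eigenvalue in the gap $(0,\frac14)$. For such maps, however, asymptotic stability can fail once the target is enlarged.

**Theorem 1.4.** *Let $Q(z)=[1:\lambda z:0]\in\mathbb{CP}^2$ with $\lambda$ large. There are $u_0\in H_Q^\infty$, arbitrarily close to $Q$ in every $H^\sigma$, whose solutions satisfy $\inf_t\|u(t)-Q\|_{L^2(\Omega)}>0$ for some ball $\Omega$.*

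**Remark 1.5.** The target $\mathbb H^2$ is reduced to the compact case by projecting to a closed hyperbolic surface. For data small in $H^\sigma$ with $\sigma>1$, one may instead modify a noncompact surface away from the image of $Q$, as in [LLOS]. The $H^\sigma$ bound then keeps the solution in the unmodified part.

**Remark 1.6.** It is conjectured in [LLOS, Remark 1.4] that every $Q_\lambda$ is asymptotically stable as a map into $\mathbb S^2$. We do not settle this when there is a gap eigenvalue or a threshold resonance. In that case we obtain only global well-posedness and Lyapunov stability. Theorem 1.4 shows that weak linearized stability and energy conservation alone cannot yield the conjecture.

### 1.2. Main ideas of the proof

*The gauge.* We regularize the data at frequency $N$ and solve (1.1). This gives a family $u^N$ with $u^1=Q$. We then transport a frame along $Q$ parallel in $N$. This imitates the caloric gauge, but now $N\partial_Nu^N$ solves (1.2) exactly, so no heat flow into $\mathcal N$ is needed.

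*The magnetic term.* The main difficulty is the term $B\cdot\nabla$, where $B$ is the deviation of the connection from that of $Q$. For a wave $w$ of frequency $K$ we prove the scale-invariant bound
$$\iint|B||\nabla w|^2\lesssim\eta K,$$
where $\eta$ is the size of the perturbation. It comes from a covariant interaction Morawetz estimate, which acts as a local smoothing estimate centered wherever the perturbation happens to be. It replaces the spatial decay of $B$, which in [LLOS] is derived from angular regularity.

### 1.3. Related works

The closest results are [LLOS], its linear companion [LLOS2], and [Li1]. The last covers holomorphic maps into nonpositively curved surfaces and small harmonic maps into Kähler manifolds. It proves scattering in $H^1$ and uses a one-particle covariant Morawetz estimate like Lemma 4.2(1). Gap eigenvalues were discovered in [LOS]. On $\mathbb R^2$, the critical theory near constant maps is due to Bejenaru, Ionescu, Kenig and Tataru [BIKT], and to Li [Li2] for Kähler targets.

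Several ideas used below come from elsewhere.

- Parallel transport in a smoothing parameter is the idea behind Tao's caloric gauge [Tao].
- Building rough solutions from regularized ones, through the linearized equation and frequency envelopes, follows Tataru [Tat].
- Interaction Morawetz estimates originate in [CKSTT] and were brought to hyperbolic space in [IS]. Their bilinear form is due to Planchon and Vega [PV].
- On Euclidean space, such bilinear estimates were combined with Strichartz estimates in related problems by Dodson [Do], Ifrim and Tataru [IT], and Zhang and Zhou [ZZ].
- The last step of Proposition 3.2 adapts Kato's growth argument [Ka].

## 2. Geometric and analytic preliminaries

### 2.1. Notation

Implicit constants depend only on $Q$ and $\mathcal N$. Polar coordinates are $(r,\theta)$. We write $\|\cdot\|$ for the spatial $L^2$ norm, $\|\cdot\|_p$ for the $L^p$ norm on $I\times\mathbb H^2$, and $\langle\cdot,\cdot\rangle$ for the real $L^2$ pairing. Set
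$$S=L^\infty_tL^2_x\cap L^4_tL^4_x\cap L^2_tL^4_x,\qquad S'=L^1_tL^2_x+L^{4/3}_tL^{4/3}_x+L^2_tL^{4/3}_x.$$

In a unitary frame, sections become $\mathbb C^n$-valued functions, $J=i$, and $D=\nabla+A$ with $A$ skew-Hermitian. The curvature of $A$ is $F$. We put $\Delta_A=D^jD_j$ and $\mathcal L_A=iD_t+\Delta_A$. Equation (1.2) becomes $(\mathcal L_A+V)\varphi=0$, where $V$ is real-linear and symmetric with $|V|\lesssim|\nabla u|^2$.

### 2.2. The weight and the frame along $Q$

**Lemma 2.1.** *With absolute constants:*

1. *$0<\omega\le1$, $\|\omega\|_{L^4}\lesssim1$, and $|\nabla\omega^2|+|\Delta\omega^2|\lesssim\omega^2$. The function $\nu(r)=e^{-2r}+\max_\theta\omega^2(r,\theta)$ is integrable and tends to zero.*
2. *$-\Delta-\frac14\ge\frac14\omega^2$.*
3. *There is a function $a_0$ with $|\nabla a_0|\le1$, $\Delta a_0=1$ and $\nabla^2a_0\ge\frac12\omega^2$.*

*Proof.* By averaging, we may take $\mu=\delta_y$. Let $\rho=d(\cdot,y)$. Part (1) follows by differentiation and from $\omega^2\le4e^{-\rho}\le4e^{-|r-r(y)|}$. For (2), the positive function $f=\operatorname{sech}(\rho/2)$ solves $(-\Delta-\frac14)f=\frac14\omega^2f$. For (3), take $a_0=2\log\cosh(\rho/2)$, up to an additive constant. ∎

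We write $G=O(\omega^2)+O_2(\eta)$ if $|G|\lesssim\omega^2+h$ with $\|h\|_2\lesssim\eta$. Hölder's inequality gives
$$\|\omega w\|_2\lesssim\|w\|_S,\qquad\|\omega f\|_{S'}\lesssim\|f\|_2,\qquad\|Gw\|_{S'}\lesssim\|\omega w\|_2+\eta\|w\|_S.\tag{2.1}$$

**Lemma 2.2.** *For $j\ge0$ we have $\nabla^{j+1}Q\in L^2$. There is a unitary frame of $Q^*T\mathcal N$ whose connection $A^Q$ satisfies*
$$|\nabla^{j+1}Q|^2+|\nabla^jA^Q|\le C_jE(Q)\,\omega^2.$$
*If $E(Q)$ is small, the $C_j$ depend only on $\mathcal N$.*

*Proof.* By $\varepsilon$-regularity, $\nabla Q$ is bounded, and uniformly so for small energy. Interior estimates then give $|\nabla^{j+1}Q(x)|^2\lesssim\int_{B(x,1)}|\nabla Q|^2$. The curvature and its covariant derivatives obey the same bound.

Transport a frame parallel along the rays from the origin. Then $A^Q=\alpha\sinh r\,d\theta$, where
$$\alpha(r,\theta)=\frac1{\sinh r}\int_0^rF_{12}(r',\theta)\sinh r'\,dr'$$
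and $F_{12}$ is the orthonormal component of the curvature. Since $\sinh r'/\sinh r\le e^{r'-r}$, we get
$$|\alpha(x)|\lesssim\int e^{-d(x,y)}|\nabla Q(y)|^2dy\lesssim E(Q)\omega^2(x).$$

For $r\ge1$, apply $\partial_r$ and $(\sinh r)^{-1}\partial_\theta$ to the formula. Angular derivatives only add factors $O(e^{r'-r})$ to the integrand, and ordinary derivatives of $F$ are converted to covariant ones by induction on $j$. For $r\le1$, argue in the same way in normal coordinates. ∎

### 2.3. Littlewood–Paley projections and Strichartz estimates

Let $G_s=e^{s\Delta}$. By the Gaussian bounds for the heat kernel, the operators $s^{j/2}\nabla^jG_s$ and $s^{1/2}G_s\operatorname{div}$ are uniformly bounded on $L^p$ for $0<s\le2$. This remains true with the weights $\omega$ and $\omega^2$. For $K\ge1$ set
$$\varphi_{\le K}=G_{K^{-2}}\varphi,\qquad\varphi_K=P_K\varphi=\varphi_{\le2K}-\varphi_{\le K},\qquad L^2_K=L^2([1,\infty),dK/K).$$
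Expanding $P_K^2$ and integrating gives
$$\mathrm{Id}=P_{\rm lo}+c_0\int_1^\infty P_K^2\,\frac{dK}K,\qquad P_{\rm lo}=\int_{1/2}^2m(s)G_s\,ds,\tag{2.2}$$
with $c_0>0$ and $m$ bounded. Define
$$\|\varphi\|_X=\|P_{\rm lo}\varphi\|_S+\|\varphi_K\|_{L^2_KS}.$$

**Lemma 2.3.** *We have*
$$\|f_K\|_{L^2_KS'}\lesssim\|f\|_{S'},\qquad\|\varphi\|_S\lesssim\|\varphi\|_X,\tag{2.3}$$
$$\|K^{-1}\nabla\varphi_{\le K}\|_{L^2_KS}+\|K^{-2}\Delta\varphi_{\le K}\|_{L^2_KS}+\|K^{-1}\nabla\varphi_K\|_{L^2_KS}\lesssim\|\varphi\|_X,\tag{2.4}$$
$$\|K^{-1}\omega\nabla\varphi_{\le K}\|_{L^2_KL^2}+\|\omega\varphi_K\|_{L^2_KL^2}\lesssim\|\omega\varphi\|_2.\tag{2.5}$$
*If $\|f^M\|_S+M^{-2}\|\nabla^2f^M\|_S\le b_M/M$ for $M\ge1$, then*
$$\Big\|\nabla\int f^M\frac{dM}M\Big\|_S\lesssim\|b\|_{L^2_M}.\tag{2.6}$$

*Proof.* Stein's theorem [St] says that $(\int_0^\infty|s\partial_sG_sf|^2ds/s)^{1/2}$ is bounded on $L^p$ for $1<p<\infty$. All exponents in $S'$ are at most $2$, so Minkowski's inequality gives the first bound in (2.3). The second follows from (2.2) by duality.

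With $q=G_{3/(16K^2)}$ we have $P_K=q(1+q+q^2+q^3)P_{2K}$. Hence $\|\nabla^j\varphi_K\|_S\lesssim K^j\|\varphi_{2K}\|_S$. Now (2.4) follows by telescoping $\varphi_{\le K}$ dyadically down to a frequency in $[1,2)$.

The first term in (2.5) is controlled by the energy identity for the heat equation with weight $\omega^2$. The second reduces to the first, because $\varphi_K$ is an integral of operators $G_s\operatorname{div}$ applied to $\nabla\varphi_{\le4K}$.

For (2.6), use $\|\nabla f\|_{L^p}\simeq\|\sqrt{-\Delta}f\|_{L^p}$ [Str], the second bound in (2.3), and $\|\nabla P_Kf^M\|_S\lesssim\min(K/M,M/K)\,b_M$. ∎

We use the dispersive estimate of Anker and Pierfelice [AP],
$$\|e^{it\Delta}\|_{L^{4/3}\to L^4}\lesssim\min(|t|^{-1/2},|t|^{-3/2}).\tag{2.7}$$
The $TT^*$ argument and the inequalities of Young and Hardy–Littlewood–Sobolev give, for $t_0\in I$,
$$\|v\|_S\lesssim\|v(t_0)\|+\|(i\partial_t+\Delta)v\|_{S'}.\tag{2.8}$$
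Since (2.7) is integrable in $t$, the resolvent $R_0(z)=(-\Delta-z)^{-1}:L^{4/3}\to L^4$ extends boundedly and continuously to each of the closed half-planes $\pm\operatorname{Im}z\ge0$.

### 2.4. The virial identities

Work on $\mathbb H^2$ or on $\mathbb H^2\times\mathbb H^2$. For a real function $a$, the operator $\Gamma=\nabla^ja\,D_j+\frac12\Delta a$ is skew-adjoint. Integration by parts gives
$$\langle-\Delta_A\Phi,\Gamma\Phi\rangle=\int\nabla^2a(D\Phi,D\Phi)-\frac14\int\Delta^2a\,|\Phi|^2+O\Big(\int|\nabla a||F_{xx}||\Phi||D\Phi|\Big),\tag{2.9}$$
$$\frac d{dt}\langle-i\Gamma\Phi,\Phi\rangle=2\langle-\Delta_A\Phi+\mathcal L_A\Phi,\Gamma\Phi\rangle+O\Big(\int|\nabla a||F_{tx}||\Phi|^2\Big).\tag{2.10}$$

### 2.5. Classical solutions

We use the standard local theory. *Data in $H^\infty_Q$ have a unique maximal solution in $C^\infty(I;H_Q^\infty)$. It continues as long as $\|\nabla u\|_{L^\infty}$ stays bounded. On compact subintervals of its lifespan it depends continuously on the data, and smoothly on parameters.*

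This is the energy method of [DW, Mc], recorded for $\mathbb H^2$ in [LLOS, §2] and [Li1, §2]; see [SW] for uniqueness. It uses only that $\nabla^jQ\in L^2\cap L^\infty$ for $j\ge1$. Indeed, since $DJ=0$, the energies $E_m=1+\sum_{j\le m}\|D^j\nabla u\|^2$ obey $E_m'\le C(\|\nabla u\|_{L^\infty})E_m$, uniformly for the parabolic approximations $\partial_tu=(J+\delta)\tau(u)$. Derivatives in a parameter solve the linearized equation with sources of lower order in the parameter, and obey analogous estimates.

## 3. The linearized operator

Let $H=-\Delta_{A^Q}-V^Q$ be $\mathcal H_Q$ written in the frame of Lemma 2.2. Then $|V^Q|\lesssim\omega^2$, and $H=-\Delta+W$ with $|Ww|\lesssim\omega^2(|w|+|\nabla w|)$. If $Q$ is holomorphic, its second variation is
$$\langle\mathcal H_Q\xi,\xi\rangle=\int|D_1\xi+JD_2\xi|^2\tag{3.1}$$
in an oriented orthonormal frame of $\mathbb H^2$. In that case $H$ is complex-linear and self-adjoint.

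### 3.1. Coercivity

*Proof of Theorem 1.3(1).* For nonpositive curvature, $\langle\mathcal H_Q\xi,\xi\rangle\ge\|\nabla|\xi|\|^2$, and Lemma 2.1(2) applies.

Let $Q$ be holomorphic. Then $H\ge0$, and its essential spectrum lies in $[\frac14,\infty)$ because $V^Q\to0$ at infinity. It remains to exclude a kernel. By (3.1), an element $\xi\in H^2$ of the kernel is a holomorphic section, so $\Delta\log|\xi|\ge-C|\nabla Q|^2$. Put $\gamma=C(-\Delta)^{-1}|\nabla Q|^2\ge0$. Then $|\xi|^2e^{-2\gamma}$ is subharmonic and tends to zero at infinity. Hence $\xi=0$. ∎

**Lemma 3.1.** *Let $u=Q+v\in H^\infty_Q$ with $\|v\|_{H^1}\le1$. Split $v=\xi+v^\perp$ into its tangential and normal parts along $Q$. Then*
$$2(E(u)-E(Q))=\langle\mathcal H_Q\xi,\xi\rangle+\|\nabla v^\perp\|^2+O(\|v\|_{H^1}^3).$$
*If $Q$ is weakly linearly stable and $\|v\|_{H^1}$ is small, then $E(u)-E(Q)\simeq\|v\|_{H^1}^2$.*

*Proof.* Let $\mathrm{II}$ be the second fundamental form. Then $v^\perp=\frac12\mathrm{II}(\xi,\xi)+O(|v|^3)$, and $\Delta Q=\mathrm{II}(\partial_jQ,\partial^jQ)$ is normal. Thus
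$$2(E(u)-E(Q))=\|\nabla v\|^2-\int\Delta Q\cdot\mathrm{II}(\xi,\xi)+O(\|v\|_{L^3}^3).$$
By the Gauss equation, $\|\nabla\xi\|^2-\int\Delta Q\cdot\mathrm{II}(\xi,\xi)=\langle\mathcal H_Q\xi,\xi\rangle$. The cross term $\langle\nabla\xi,\nabla v^\perp\rangle=-\langle(\Delta\xi)^\perp,v^\perp\rangle$ is cubic, since $|(\Delta\xi)^\perp|\lesssim|\xi|+|\nabla\xi|$.

Finally, weak linearized stability and the boundedness of $V^Q$ give $\langle\mathcal H_Q\xi,\xi\rangle\simeq\|\xi\|_{H^1}^2$. ∎

### 3.2. Local energy decay

**Proposition 3.2.** *If $Q$ is holomorphic and strongly linearly stable, then $\|\omega w\|\lesssim\|\omega^{-1}(H-z)w\|$ for $w\in H^2$ and $z\notin\mathbb R$.*

Theorem 1.3(2) follows. Extend the forcing by zero beyond the interval, damp the solution by $e^{-\delta|t|}$, apply Plancherel's theorem in $t$, and let $\delta\to0$.

*Proof.* Otherwise there are solutions of $(H-z_n)w_n=f_n$ with $\|\omega w_n\|=1$ and $\|\omega^{-1}f_n\|\to0$. We may assume that $\operatorname{Im}z_n$ has a fixed sign.

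**Step 1: Compactness.** Pairing with $w_n$ and with $iw_n$ gives, for large $n$,
$$\operatorname{Re}z_n>\tfrac14,\qquad|\operatorname{Im}z_n|\,\|w_n\|^2\to0,\qquad\|Dw_n\|^2\lesssim|z_n|\|w_n\|^2.$$
In particular $\operatorname{Im}z_n\to0$. Pairing with $\omega^2w_n$ gives $\|\omega Dw_n\|^2=\operatorname{Re}z_n+O(1)$. On the other hand, (2.9) with $a=a_0$ gives
$$\|\omega Dw_n\|^2\lesssim1+\|\omega Dw_n\|+|z_n|^{1/2}.$$
So $z_n$ and $\|\omega\nabla w_n\|$ are bounded, and along a subsequence $z_n\to z=\frac14+\zeta^2$ with $\zeta\ge0$.

The sequence $f_n-Ww_n$ is bounded in $\omega L^2\subset L^{4/3}$. Hence $w_n=R_0(z_n)(f_n-Ww_n)$ is bounded in $L^4$. By local elliptic estimates, a subsequence converges to some $w$ in $H^1_{\rm loc}$ and weakly in $L^4$. Since $\omega\in L^4$, we get $\|\omega w\|=1$. Also $Hw=zw$ and $w=-R_0(z)Ww$.

**Step 2: The case $\zeta=0$.** Let $w^\delta=-R_0(\frac14-\delta)Ww\in H^2$. As $\delta\downarrow0$, $w^\delta\to w$ in $L^4$, and then in $W^{1,4}$ by the equation. Therefore
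$$(H-\tfrac14+\delta)w^\delta=W(w^\delta-w)\to0\quad\text{in }L^{4/3}.$$
Pairing with $w^\delta$ and using strong linearized stability gives $\|\omega w^\delta\|\to0$. This is a contradiction.

**Step 3: The case $\zeta>0$.** For $m\ge0$ put $g=e^{mr}(\sinh r)^{1/2}w$. Then, for $r\ge1$,
$$D_r^2g+(m^2+\zeta^2)g+\sinh^{-2}r\,D_\theta^2g=2mD_rg+O(\nu)g.$$
With norms in $L^2(d\theta)$, set
$$p_m=\|D_rg\|^2+(m^2+\zeta^2)\|g\|^2,\qquad q_m=\sinh^{-2}r\,\|D_\theta g\|^2,\qquad\mathcal F_m=p_m-q_m.$$
Differentiation gives $\mathcal F_m'=4m\|D_rg\|^2+2q_m\coth r+O(\nu)(p_m+q_m)$. Hence, with $C$ and $r_0$ independent of $m$,
$$\mathcal F_m'\ge q_m-C\nu\mathcal F_m\qquad(r\ge r_0).\tag{3.2}$$
Since $\nu$ is integrable, $\liminf_{r\to\infty}\mathcal F_m\le0$ implies $\mathcal F_m\le0$ on $[r_0,\infty)$.

Repeat the computation for $w_n$, with $m=0$ and with $\operatorname{Re}z_n-\frac14$ in place of $\zeta^2$. It gives (3.2) up to an error whose integral is
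$$\lesssim|\operatorname{Im}z_n|\,\|w_n\|\|w_n\|_{H^1}+\|\omega^{-1}f_n\|\to0.$$
The functional of $w_n$ is integrable in $r$, so it is at most $o(1)$ on $[r_0,\infty)$. In the limit, $\mathcal F_0\le0$ there.

Suppose now that $\mathcal F_m\le0$ on $[r_0,\infty)$. Then $p_m\le q_m$ and $-\mathcal F_m\le q_m$. By (3.2), the nonnegative function $\mathcal E=-\mathcal F_m\exp(C\int_{r_0}^r\nu)$ satisfies $\mathcal E'\le-\mathcal E$ and $\mathcal E'\le-q_m$. Therefore $\int_r^\infty p_m\lesssim_me^{-r}$. It follows that $p_{m+1/4}\lesssim_me^{r/2}p_m$ is integrable, and so $\mathcal F_{m+1/4}\le0$ on $[r_0,\infty)$.

By induction, $m^2\|w(r)\|^2\le\sinh^{-2}r\,\|D_\theta w(r)\|^2$ for all $m\in\frac14\mathbb N$ and $r\ge r_0$. Thus $w$ vanishes for $r\ge r_0$, and $w=0$ by unique continuation. This is again a contradiction. ∎

**Remark 3.3.** The condition in [LLOS, Definition 1.3] says that $\mathcal H_Q-\frac14$ is nonnegative, and bounded below as an operator from a space $\mathbf H^1_{thr}$ to its dual. Its form is bounded on that space, so it is coercive by Cauchy–Schwarz. The norm of $\mathbf H^1_{thr}$ dominates $\|(1+r)^{-1}\xi\|$. For the maps considered there, $|\nabla Q|\lesssim e^{-r}$ and hence $\omega^2\lesssim e^{-r/2}$. So their condition implies ours.

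## 4. Dispersive theory for time-dependent connections

In this section $I=[0,T]$, $0<\eta\le1$, and all functions lie in $C^1(I;H^\infty)$. Constants are independent of $T$, and every statement also holds with time reversed.

### 4.1. Morawetz estimates

**Definition 4.1.** For $K\ge1$, a connection $A$ is *$K$-regular* if $|A_x|\lesssim\omega^2+h$ with $\|h\|_4\lesssim\eta$, and
$$\|A_x\|_\infty\lesssim K,\qquad F_{xx}=O(\omega^2)+O_2(\eta),\qquad\|F_{tx}\|_2\lesssim\eta K.$$
For such $A$ we set
$$\|w\|_{Y_K(A)}=\|w\|_S+K^{-1}\|\nabla w\|_S+\|\mathcal L_Aw\|_{S'}.$$

Both $A^Q$ and the trivial connection are $K$-regular for every $K$. Note that $\|Dw\|_S\lesssim K\|w\|_{Y_K(A)}$.

**Lemma 4.2.** *Let $A$ be $K$-regular and $Y=\|w\|_{Y_K(A)}$.*

1. *With $m=\|w(0)\|+\|\mathcal L_Aw\|_{S'}+\|\omega w\|_2$,*
$$K^{-1/2}\|\omega\nabla w\|_2\lesssim m^{1/4}Y^{3/4}+\eta^{1/2}Y\lesssim Y.$$
2. *If $1\le M\le K$ and $A'$ is $M$-regular, then*
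$$M\int_I\iint_{d(x,y)\le1/M}|\nabla w(x)|^2|\chi(y)|^2\,dx\,dy\,dt\lesssim KY^2\|\chi\|^2_{Y_M(A')}.$$

*Proof.* (1) The mass identity gives $\|w\|_{L^\infty_tL^2_x}^2\lesssim mY$, and $m\lesssim Y$. Integrate (2.10) with $a=a_0$, for which $\Delta^2a_0=0$. The boundary terms are $O(Km^{1/2}Y^{3/2})$. The forcing term is $O(KmY)$, and the curvature terms are $O(KmY+\eta KY^2)$. This bounds $\|\omega Dw\|_2^2$. To pass to $\nabla w$, use $\|\omega A_xw\|_2\lesssim m+\eta Y$.

(2) Normalize both norms to $1$. Consider $\Phi=w(x)\otimes\chi(y)$ with the product connection. Its forcing is $\mathcal L_Aw\otimes\chi+w\otimes\mathcal L_{A'}\chi$.

Fix a smooth nondecreasing $\beta$ with $\beta(s)=s/2$ on $[0,1]$ and $\beta=1$ on $[3,\infty)$. Let $a=\vartheta(d(x,y))$, where $\vartheta'(\rho)=\beta(M\rho)$. Then $a$ is smooth, $|\nabla a|\lesssim1$ and $|\Delta a|\lesssim M$. It is convex, because $d$ is convex on $\mathbb H^2\times\mathbb H^2$. Where $d\le1/M$, it equals $Md^2/4$ up to a constant, so
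$$\nabla^2a(D\Phi,D\Phi)\ge\tfrac M4|Dw(x)|^2|\chi(y)|^2-CM|w(x)|^2|D\chi(y)|^2.$$
By Schur's test, the last term contributes $O(M^{-1}\|w\|_4^2\|D\chi\|_4^2)=O(M)$.

The bi-Laplacian of $a$ on the product is $4(\Delta^2\vartheta)(d)$. It is $O(M^3)$ for $d\le3/M$, and it equals $4\cosh d/\sinh^3d$ beyond. Its integral in either variable is $O(M)$. So it contributes $O(M\|w\|_4^2\|\chi\|_4^2)=O(M)$.

The boundary terms in (2.10) are $O(K)$. Each curvature or forcing term has its curvature or forcing in just one of the two variables. Integrate in the other variable using the $L^\infty_tL^2_x$ norms, and then use (2.1). Since $M\le K$, each such term is $O(K)$.

This proves the estimate with $Dw$ in place of $\nabla w$. The difference contributes at most $M\|A_xw\|_2^2\|\chi\|_{L^\infty_tL^2_x}^2\lesssim M$. ∎

### 4.2. The main linear estimate

**Definition 4.3.** A pair $(A,V)=(A^Q+B,V^Q+V')$ is an *$\eta$-perturbation* if the following hold.

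- **(P1)** $\|B_t\|_2+\|B_x\|_2+\|B_x\|_4+\|\nabla B_x\|_2+\|V'\|_2\lesssim\eta$.
- **(P2)** For each $K\ge1$ there is a $K$-regular connection $A^K$ such that $A^K-A^Q$ obeys the bounds for $B$ in (P1), and $\|A_x-A^K_x\|_2\lesssim\eta/K$.
- **(P3)** $\iint|B_x||\nabla w|^2\lesssim\eta K\|w\|^2_{Y_K(A')}$ for every $K\ge1$ and every $K$-regular $A'$.

**Proposition 4.4.** *There is $T_0(Q)>0$ with the following property. Suppose that $T\le T_0$ or that $Q$ has local energy decay. If $(A,V)$ is an $\eta$-perturbation with $\eta$ small, then*
$$\|\varphi\|_S\lesssim\|\varphi(0)\|+\|(\mathcal L_A+V)\varphi\|_{S'}.$$

The proof needs a commutator estimate and a trilinear estimate.

**Lemma 4.5.** *We have*
$$\|[P_K,B\cdot\nabla]\varphi\|_{L^2_KS'}\lesssim\|\nabla B_x\|_2\|\varphi\|_X,\qquad\|[P_K,A^Q\cdot\nabla]\varphi\|_{L^2_KS'}\lesssim\|\omega\varphi\|_2.$$

*Proof.* For a matrix-valued vector field $b$, put $q=\operatorname{div}b$ and $\pi_{jk}=\nabla_jb_k+\nabla_kb_j-q\,g_{jk}$, where $g$ is the metric. Then $[\Delta,b\cdot\nabla]f=\operatorname{div}(\pi\nabla f)+q\Delta f$. With $\varphi^s=G_s\varphi$, Duhamel's formula gives
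$$[G_\sigma,b\cdot\nabla]\varphi=\int_0^\sigma G_{\sigma-s}\big(\operatorname{div}(\pi\nabla\varphi^s)+q\Delta\varphi^s\big)\,ds.\tag{4.1}$$

Take $b=B_x$. By (2.4), the function $\alpha(s)=s^{1/2}\|\nabla\varphi^s\|_4+s\|\Delta\varphi^s\|_4$ has norm $\lesssim\|\varphi\|_X$ in $L^2((0,1),ds/s)$. Write $\equiv$ for equality up to terms of size $\|\nabla b\|_2\|\varphi\|_X$ in $L^2(d\sigma/\sigma;L^{4/3}_{t,x})$.

The first term of (4.1) has $L^{4/3}$ norm at most
$$C\|\nabla b\|_2\int_0^1(1-\rho)^{-1/2}\rho^{-1/2}\alpha(\rho\sigma)\,d\rho,$$
so it is $\equiv0$. In the second term we may replace $G_{\sigma-s}$ by $G_\sigma$, since their difference has norm $O(s/\sigma)$ on $L^{4/3}$. Because $\Delta\varphi^s=\partial_s\varphi^s$, we obtain
$$[G_\sigma,b\cdot\nabla]\varphi\equiv G_\sigma(q\varphi^\sigma)-G_\sigma(q\varphi).$$

Next, $[\Delta,\psi]f=\operatorname{div}(f\nabla\psi)+\nabla\psi\cdot\nabla f$. Duhamel's formula with $\psi=\varphi^\sigma$ therefore gives
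$$\|G_\sigma(q\varphi^\sigma)-(G_\sigma q)\varphi^\sigma\|_{4/3}\lesssim\|q\|_2\,\alpha(\sigma).$$
Subtracting the resulting identities at $\sigma/4$ and at $\sigma=K^{-2}$, we find
$$[P_K,b\cdot\nabla]\varphi\equiv(P_Kq)\varphi^{\sigma/4}+(G_\sigma q)\varphi_K-P_K(q\varphi).$$
These three terms are bounded in $L^2_KS'$ by Plancherel's theorem, by the definition of $X$, and by (2.3), respectively.

For $b=A^Q$, write $q\Delta f=\operatorname{div}(q\nabla f)-\nabla q\cdot\nabla f$. All coefficients are $O(\omega^2)$. So the $S'$ norm of (4.1) is $\lesssim\int_0^\sigma(\sigma-s)^{-1/2}\|\omega\nabla\varphi^s\|_2\,ds$. Now use (2.5). ∎

Given a choice of $K$-regular connections $A^K$, define
$$\|\varphi\|_Z=\|\varphi\|_X+\big\|\|\varphi_K\|_{Y_K(A^K)}\big\|_{L^2_K},\qquad\mathfrak z(\varphi)=\|K^{-1/2}\omega\nabla\varphi_K\|_{L^2_KL^2}.$$

**Lemma 4.6.** *Assume (P1) and (P3). For any choices of connections in the two $Z$ norms, the space-time pairings satisfy*
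$$|\langle B\cdot\nabla\varphi,v\rangle|\lesssim\eta\|\varphi\|_Z\|v\|_Z,\qquad|\langle A^Q\cdot\nabla\varphi,v\rangle|\lesssim(\mathfrak z(\varphi)+\|\omega\varphi\|_2)\|v\|_Z.$$

*Proof.* Let $\varrho=|B_x|/\eta$ or $\varrho=\omega^2$. Both $\varrho$ and $|\nabla\varrho|$ are $O(\omega^2)+O_2(1)$. By (P3) or Lemma 4.2(1),
$$\|K^{-1/2}\varrho^{1/2}\nabla v_K\|_{L^2_KL^2}\lesssim\|v\|_Z.\tag{4.2}$$
By telescoping, (4.2) also holds for $v_{\le K}$. Hence it holds for $\tilde v=-K^2\int_{1/(4K^2)}^{1/K^2}G_sv\,ds$, which satisfies $v_K=K^{-2}\Delta\tilde v$. Integrating by parts,
$$K\iint\varrho|v_K|^2\le K^{-1}\iint\big(\varrho|\nabla\tilde v||\nabla v_K|+|\nabla\varrho||\nabla\tilde v||v_K|\big).$$
With (4.2), (2.1) and (2.4), this gives
$$\|K^{1/2}\varrho^{1/2}v_K\|_{L^2_KL^2}\lesssim\|v\|_Z.\tag{4.3}$$

For $b=B_x$ or $b=A^Q$, identity (2.2) gives
$$\langle b\cdot\nabla\varphi,v\rangle=\langle b\cdot\nabla\varphi,P_{\rm lo}v\rangle+c_0\int_1^\infty\big\langle[P_K,b\cdot\nabla]\varphi+b\cdot\nabla\varphi_K,\,v_K\big\rangle\frac{dK}K.$$
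In the first term, move the derivative off $\varphi$ and use (2.1). The commutator is handled by Lemma 4.5. The last term is handled by Cauchy–Schwarz, (4.3) for $v$, and either (4.2) for $\varphi$ or the definition of $\mathfrak z$. ∎

*Proof of Proposition 4.4.* Let $f=(\mathcal L_A+V)\varphi$ and $d_0=\|\varphi(0)\|+\|f\|_{S'}+\|\omega\varphi\|_2$. Define $\|\varphi\|_Z$ with the connections from (P2). It is finite because $\varphi$ is smooth.

**Step 1: The frequency-localized equations.** By (P1),
$$(i\partial_t+\Delta)\varphi=f-2A\cdot\nabla\varphi+\mathcal V\varphi,\qquad\mathcal V=O(\omega^2)+O_2(\eta).\tag{4.4}$$
With $\mathcal V^K$ of the same type,
$$\mathcal L_{A^K}\varphi_K=P_K(f+\mathcal V\varphi)-2[P_K,A\cdot\nabla]\varphi+2(A^K-A)\cdot\nabla\varphi_K+\mathcal V^K\varphi_K.$$
By Lemmas 2.3 and 4.5 and (P2), the right side is $O(d_0+\eta\|\varphi\|_X)$ in $L^2_KS'$. Together with Lemma 4.2(1), this gives
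$$\|\varphi\|_Z\lesssim\|\varphi\|_X+d_0,\qquad\mathfrak z(\varphi)\lesssim(d_0+\eta\|\varphi\|_Z)^{1/4}\|\varphi\|_Z^{3/4}+\eta^{1/2}\|\varphi\|_Z.\tag{4.5}$$

**Step 2: Duality.** To estimate $\|\varphi\|_X$, pair $\varphi$ with
$$g=P_{\rm lo}g^0+\int P_Kg^K\frac{dK}K,\qquad\|g^0\|_{S'}+\|g^K\|_{L^2_KS'}\le1.$$
On $L^p$ we have $\|P_MP_K\|\lesssim\min(K/M,M/K)^2$ and $\|P_{\rm lo}P_K\|\lesssim K^{-2}$. Hence $\|P_{\rm lo}g\|_{S'}+\|P_Mg\|_{L^2_MS'}\lesssim1$.

Solve $(i\partial_t+\Delta)v=g$ with $v(T)=0$. By (2.8) and (2.4), $\|v\|_Z\lesssim1$ with the trivial connection. Pairing (4.4) with $v$ and using Lemma 4.6 gives
$$\|\varphi\|_X\lesssim d_0+\mathfrak z(\varphi)+\eta\|\varphi\|_Z.\tag{4.6}$$
For small $\eta$, (4.5), (4.6) and Young's inequality yield
$$\|\varphi\|_Z\lesssim\|\varphi(0)\|+\|f\|_{S'}+\|\omega\varphi\|_2.\tag{4.7}$$

**Step 3: Removing the local term.** If $T\le T_0$, then $\|\omega\varphi\|_2\le T_0^{1/2}\|\varphi\|_S$, and this term is absorbed for small $T_0$.

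Suppose instead that $Q$ has local energy decay. Let $g$ be a test function with $\|g\|_2=1$. Solve $(i\partial_t-H)v=\omega g$ with $v(T)=0$. Then $\|\omega v\|_2\lesssim1$, so (4.7) with $B=V'=0$ gives $\|v\|_Z\lesssim1$. The operator $i\partial_t-H$ is formally symmetric for the real pairing, and
$$(i\partial_t-H)\varphi=f-2B\cdot\nabla\varphi+O_2(\eta)\varphi.$$
By Lemma 4.6, $|\langle\omega\varphi,g\rangle|\lesssim\|\varphi(0)\|+\|f\|_{S'}+\eta\|\varphi\|_Z$. Inserting this in (4.7) finishes the proof. ∎

*Proof of Theorem 1.3(3).* Repeat Steps 1 and 2 with $B=V'=0$ and $\varphi(0)=0$. By Lemmas 2.1 and 2.2, the constants are uniform for small $E(Q)$, and $A^Q$ and $\mathcal V$ carry a factor $E(Q)$. Thus
$$\|\varphi\|_Z\lesssim\|\varphi\|_X+\|f\|_{S'},\qquad\|\varphi\|_X\lesssim\|f\|_{S'}+E(Q)\|\varphi\|_Z.$$
For small $E(Q)$ we get $\|\varphi\|_S\lesssim\|f\|_{S'}$. By (2.1), this implies local energy decay. ∎

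## 5. The Schrödinger maps evolution and the core bootstrap argument

### 5.1. Regularized solutions

Let $\epsilon=\|u_0-Q\|_{H^1}>0$ be small, and let $\Lambda=\sqrt{-\Delta}\ge\frac12$. Fix $\psi\in C_c^\infty((-\frac12,\frac12))$ equal to $1$ near $0$. For $N\ge1$ define
$$y^N=\psi(\Lambda/N)(u_0-Q),\qquad\dot y^N=N\partial_Ny^N,\qquad c_N=\big\|\min(\Lambda/N,N/\Lambda)^{1/4}\Lambda(u_0-Q)\big\|.$$
Then $y^1=0$, and
$$N\|\dot y^N\|\lesssim c_N,\qquad\|c\|_{L^2_N}+\sup_Nc_N\lesssim\epsilon,\qquad c_M\le\max(M/N,N/M)^{1/4}c_N.$$
Moreover, $\|\nabla^jy^N\|_{L^\infty}\lesssim\epsilon N^j$ for $j\ge1$, and $\|u_0-Q-y^N\|\lesssim\epsilon/N$.

As in [SU], compare the value of $Q+y^N$ at a point with the values of $u_0$ on the ball of radius $\epsilon^{1/2}/N$ around it. Averaging over the ball gives $\operatorname{dist}(Q+y^N,\mathcal N)\lesssim\epsilon^{1/2}$. So we may define $u_0^N=\Pi(Q+y^N)\in H^\infty_Q$, where $\Pi$ is the nearest-point projection. Note that $u_0^N\to u_0$ in $L^2$.

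Let $u^N$ be the classical solution with data $u_0^N$, and put
$$v^N=u^N-Q,\qquad\phi^N=N\partial_Nu^N.$$
Then $u^1=Q$, $v^N=\int_1^N\phi^M\,dM/M$, and both $\phi^N$ and $\partial_tu^N$ solve (1.2) at $u^N$. The chain rule and integration in $N$ give
$$\|\nabla^j\phi^N(0)\|\lesssim N^j\|\dot y^N\|\quad(j\ge0),\qquad\|\nabla^jv^N(0)\|\lesssim N^{j-1}c_N\quad(j\ge2).\tag{5.1}$$

**Proposition 5.1.** *Suppose that $T\le T_0$ or that $Q$ has local energy decay. If $\epsilon$ is small, every $u^N$ exists on $[0,T]$, and*
$$\|\nabla^j\phi^N\|_S\lesssim N^j\|\dot y^N\|\quad(0\le j\le6),\qquad\|\nabla^jv^N\|_S\lesssim N^{j-1}c_N\quad(2\le j\le8).\tag{5.2}$$

### 5.2. Proof of Proposition 5.1

Fix $N_*<\infty$. Set $b_N=C_0c_N$ and $\eta=C_0\epsilon$. Assume that, for $1\le N\le N_*$,
$$\|\nabla^j\phi^N\|_S\le N^{j-1}b_N\quad(0\le j\le6),\qquad\|\nabla^jv^N\|_S\le N^{j-1}b_N\quad(2\le j\le8).\tag{5.3}$$
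For small $\eta$, we prove (5.2) with constants independent of $C_0$, $N_*$ and $T$. Choosing $C_0$ large and then $\epsilon$ small closes a continuity argument in $T$. The argument starts by (5.1), and the solutions continue because (5.3) bounds $\|\nabla u^N\|_\infty$.

**Step 1: Products.** Integration in $N$, (2.6) and the Gagliardo–Nirenberg inequality give
$$\begin{gathered}\|v^N\|_S+\|\nabla v^N\|_S\lesssim\min(\eta,N^{1/4}b_N),\\ \|\phi^N\|_\infty\lesssim b_N,\qquad\|\nabla^jv^N\|_\infty\lesssim N^jb_N\quad(1\le j\le6).\end{gathered}\tag{5.4}$$

A *differential polynomial of order $m$* is a finite sum $\mathcal G[u]$ of contractions $G(u)\nabla^{j_1}u\cdots\nabla^{j_p}u$, with $G$ smooth, $p\ge1$, $j_i\ge1$ and $\sum j_i\le m$. It is *nonlinear* if $p\ge2$ in every term. For $u=u^N$,
$$\begin{aligned}\|\mathcal G[u]\|_\infty&\lesssim N^m&&(m\le6),\\ \|\mathcal G[u]-\mathcal G[Q]\|_S&\lesssim N^{m-1}b_N&&(2\le m\le8),\\ \|\mathcal G[u]-\mathcal G[Q]\|_2&\lesssim\eta N^{m-2}&&(m\le8,\ \mathcal G\text{ nonlinear}).\end{aligned}\tag{5.5}$$
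To see this, substitute $u=Q+v^N$ and use $|G(u)-G(Q)|\lesssim|v^N|$. The first bound is immediate. For the second, put the most differentiated factor of $v^N$ in $S$ and the others in $L^\infty$. For the third, put the two most differentiated factors of $v^N$ in $L^4_{t,x}$ and the others in $L^\infty$. If there is only one such factor, put it in $L^2_tL^4_x$ and put a derivative of $Q$ in $L^4_x$.

In particular, $\|\partial_tu^N\|_S\lesssim Nb_N$.

**Step 2: Time derivatives.** Let $\xi$ solve (1.2) at $u=u^N$, and set
$$[\xi]_N=\sum_{k\le6}N^{-k}\|\nabla^k\xi\|_S.$$
Use the equations to replace time derivatives by spatial ones. By the first bound in (5.5), for $j\le3$,
$$|\Delta^j\xi-J^{-j}D_t^j\xi|\lesssim\sum_{k<2j}N^{2j-k}|\nabla^k\xi|.$$
Interior elliptic estimates on balls of radius $1/N$, followed by Sobolev embedding for the second bound below, give
$$[\xi]_N\simeq\sum_{j\le3}N^{-2j}\|D_t^j\xi\|_S,\tag{5.6}$$
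$$|\xi(x)|^2+N^{-2}|\nabla\xi(x)|^2\lesssim N^2\sum_{j\le2}N^{-4j}\int_{B(x,1/N)}|D_t^j\xi|^2.\tag{5.7}$$

Since $DJ=0$, the commutator of $D_t$ with $\mathcal L=JD_t-\mathcal H_u$ has order one. Each of its coefficients is a product containing $\partial_tu$ or $D\partial_tu$, and at least one other derivative of $u$. By induction,
$$\mathcal LD_t^j\xi=\sum_{k\le2j}\mathcal G_{j,k}[u]\nabla^k\xi,$$
where $\mathcal G_{j,k}$ is nonlinear of order $2j+2-k$. Also $\mathcal G_{j,k}[Q]=0$, because $\tau(Q)=0$. The third bound in (5.5) now gives
$$\sum_{j\le3}N^{-2j}\|\mathcal LD_t^j\xi\|_{S'}\lesssim\eta[\xi]_N.\tag{5.8}$$

**Step 3: The gauge.** Transport the frame of Lemma 2.2 parallel in $N$. Let $A(N)$ and $V(N)$ be the resulting connection and potential. They equal $A^Q$ and $V^Q$ at $N=1$. Write $\dot A=N\partial_NA$ and $\dot V=N\partial_NV$. In this gauge $\dot A_\alpha$ is the matrix of $R(\phi^N,\partial_\alpha u^N)$. Dropping the superscripts $N$, we have
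$$\begin{aligned}|\dot A_\alpha|&\lesssim|\phi||\partial_\alpha u|,\\ |\nabla\dot A_x|+|\dot V|&\lesssim|D\phi||\nabla u|+|\phi||\nabla^2u|+|\phi||\nabla u|(|\nabla u|+|A_x|).\end{aligned}\tag{5.9}$$

Let $\gamma_N=b_N^2+N^{-1/2}b_N$, so that $\int\gamma_N\,dN/N\lesssim\eta$. By (5.3) and (5.4),
$$\begin{gathered}\big\||\phi||\nabla u|\big\|_{L^4_{t,x}\cap L^2_tL^4_x}+\big\||\phi|(|\partial_tu|+|\nabla^2u|)\big\|_2\lesssim\gamma_N,\\ \big\||\phi||\nabla u|\big\|_2\lesssim b_N/N,\qquad\big\||\phi||\nabla u|\big\|_\infty\lesssim N.\end{gathered}\tag{5.10}$$
Thus $\|A_x(N)-A^Q\|_4\lesssim\eta$ and $\|A_x(N)\|_\infty\lesssim N$. Also
$$|F_{xx}|+|V|\lesssim\omega^2+|\nabla v^N|^2,\qquad|F_{tx}|\lesssim|\partial_tu||\nabla u|.$$
Hence $A(N)$ is $K$-regular for every $K\ge N$.

**Step 4: Bilinear estimates.** By (5.3), (5.5) and (5.8), the components of $M^{-2j}D_t^j\phi^M$ have norm $O(b_M/M)$ in $Y_M(A(M))$ for $j\le2$. Let $M\le K$, and let $\|w\|_{Y_K(A')}=1$ for some $K$-regular $A'$. Then (5.7) and Lemma 4.2(2) give
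$$\big\|(M|\phi^M|+|\nabla\phi^M|)\,|\nabla w|\big\|_2\lesssim b_M(MK)^{1/2}.\tag{5.11}$$
We have $|\nabla u^M|\lesssim\omega+\int_1^M|\nabla\phi^{M'}|\,dM'/M'$. Lemma 4.2(1) and the slow variation of $b$ therefore give
$$\big\||\nabla u^M|\,|\nabla w|\big\|_2\lesssim(1+b_MM^{1/2})K^{1/2}.\tag{5.12}$$

We now check that $(A(N),V(N))$ is an $\eta$-perturbation.

For (P1), note that $|\nabla u|+|A_x|$ is bounded in $L^4_{t,x}+L^\infty_tL^4_x$. So (5.10) bounds the last two terms in (5.9) by $\gamma_N$ in $L^2_{t,x}$. Apply (5.12) with $K=M=N$ to the components of $\phi^N$. Together with the preceding bound, this gives $\||D\phi||\nabla u|\|_2\lesssim\gamma_N$. Integration in $N$ proves (P1).

For (P2), take $A^K=A(\min(K,N))$. By (5.10),
$$\|A_x(N)-A^K_x\|_2\lesssim\int_K^\infty\frac{b_M}M\frac{dM}M\lesssim\frac\eta K.$$

For (P3), combine this with (5.9), (5.11) and (5.12):
$$\iint|B_x||\nabla w|^2\lesssim\frac\eta K\|\nabla w\|_4^2+\int_1^{\min(K,N)}\frac{b_M}M(MK)^{1/2}(1+b_MM^{1/2})K^{1/2}\frac{dM}M.$$
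The integrand equals $K\gamma_M$, so the right side is $O(\eta K)$.

**Step 5: Closing the bootstrap.** Apply Proposition 4.4 to $D_t^j\xi$ for $j\le3$. By (5.6) and (5.8), and after absorbing $\eta[\xi]_N$,
$$[\xi]_N\lesssim\sum_{k\le6}N^{-k}\|\nabla^k\xi(0)\|.\tag{5.13}$$
Taking $\xi=\phi^N$ and using (5.1) gives the first bound in (5.2). Integration in $N$ gives the second for $j\le6$. It also improves (5.4), with $c_N$ in place of $b_N$, except for the $L^\infty$ bounds with $j=5,6$.

Now take $\xi=\partial_tu^N$. By (5.1), the second bound in (5.5) holds at $t=0$ in $L^2_x$ with $c_N$ in place of $b_N$. So (5.13) gives $\|\nabla^k\partial_tu^N\|_S\lesssim N^{k+1}c_N$ for $k\le6$.

Finally,
$$\Delta v^N=-J\partial_tu^N+\mathcal G[u^N]-\mathcal G[Q],\qquad\mathcal G[u]=\mathrm{II}(\partial_ju,\partial^ju).$$
Apply elliptic estimates to this equation, first for $j=7$ and then for $j=8$. The $j-2$ derivatives of the right side are estimated as in (5.5). This uses at most $j-1$ derivatives of $v^N$ in $S$ and at most four in $L^\infty$, and those bounds have already been improved. This proves (5.2). ∎

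## 6. Proofs of the main theorems

### 6.1. Proof of Theorem 1.2

Let $I=\mathbb R$ if $Q$ has local energy decay, and $I=[-T_0,T_0]$ otherwise.

**Step 1: Construction and continuity.** By (5.2) and (2.6), for $N<N'$,
$$\|u^{N'}-u^N\|_S+\|\nabla(u^{N'}-u^N)\|_S\lesssim\Big(\int_N^\infty c_M^2\frac{dM}M\Big)^{1/2}.\tag{6.1}$$
Thus $u^N$ converges uniformly in $H^1$ to a map $u\in C(I;H^1_Q)$ with $u(0)=u_0$. It solves (1.1) in the sense of distributions, and
$$\|u-Q\|_S+\|\nabla(u-Q)\|_S\lesssim\epsilon.$$
At $t=0$, (6.1) also shows that smooth data are dense.

The envelope $c\in L^2_N$ depends continuously on $u_0\in H^1_Q$. So the right side of (6.1) tends to zero uniformly on compact sets of data. For fixed $N$, the map $u_0\mapsto u_0^N$ is continuous into $H^\infty_Q$. By §2.5, $u_0\mapsto u$ is therefore continuous, locally uniformly in time.

**Step 2: Higher regularity.** The first bound in (5.2) for $j=0$ and $j=6$, with Schur's test in the spectral variable, gives
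$$\sup_{t\in I}\|v^N(t)\|_{H^\sigma}^2\lesssim\int M^{2\sigma}\|\dot y^M\|^2\frac{dM}M\lesssim\|u_0-Q\|_{H^\sigma}^2\qquad(1\le\sigma\le5).$$
If $u_0\in H^\infty_Q$, then $u_0^N\to u_0$ in $H^\infty_Q$. So $u$ agrees with the classical solution wherever both are defined. The case $\sigma=3$ bounds $\|\nabla u\|_\infty$, so the classical solution exists on all of $I$.

This proves part (1) under local energy decay, together with the bounds in part (2).

If $Q$ is weakly linearly stable, then energy conservation, Lemma 3.1 and continuity in time give $\|u(t)-Q\|_{H^1}\lesssim\epsilon$ on the whole lifespan of a classical solution. The construction can therefore be iterated with the fixed time step $T_0$. This proves part (1) in the remaining case.

**Step 3: Decay.** From now on, assume local energy decay. For fixed $N$, the function $v^N$ lies in $L^4_{t,x}$, is Lipschitz in time with values in $L^4$, and is bounded in $H^8$. Hence $v^N(t)\to0$ in $L^4$, and by interpolation in $W^{1,\infty}$. With (6.1), this gives $u(t)\to Q$ in $H^1_{\rm loc}$.

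If $u_0\in H_Q^\sigma$ with $\sigma>1$, then
$$\|u-u^N\|_\infty\lesssim\int_N^\infty M\|\dot y^M\|\frac{dM}M\lesssim N^{1-\sigma}\|u_0-Q\|_{H^\sigma}.$$
This gives the uniform convergence.

**Step 4: Scattering.** By Proposition 4.4, $U(t)$ is uniformly bounded on $L^2$. It commutes with $J\mathcal H_Q$, so it is uniformly bounded on $H^2$, and hence on $H^1$.

Fix $N$, and let $\xi^N$ be the tangential part of $v^N$ along $Q$. Taylor expansion of (1.1) at $Q$ gives
$$|(\partial_t+J\mathcal H_Q)\xi^N|\lesssim_N\sum_{j\le2}|\nabla^jv^N|^2.$$
The right side lies in $L^1_tL^2_x$, because $\nabla^jv^N\in L^2_tL^4_x$. Thus $U(-t)\xi^N(t)$ converges in $L^2$ as $t\to\pm\infty$. It is bounded in $H^2$, so it converges in $H^1$ to limits $\xi^N_\pm$.

The normal part $v^N-\xi^N=O(|v^N|^2)$ tends to zero in $L^2$ and is bounded in $H^2$. Therefore $\|v^N(t)-U(t)\xi^N_\pm\|_{H^1}\to0$. By (6.1), the $\xi^N_\pm$ are Cauchy in $H^1$, and their limits $\xi_\pm$ have the required property. ∎

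### 6.2. Proof of Theorem 1.4

The map $Q$ is holomorphic and has finite energy, so Theorem 1.2(1) applies.

**Step 1: Spectrum below $\frac14$.** Use affine coordinates $[1:Z_1:Z_2]$. The section $e=\partial/\partial Z_2$ along $Q$ is holomorphic and normal to the line $\{Z_2=0\}$, and $|e|^2$ is a constant multiple of $(1+\lambda^2|z|^2)^{-1}$.

Let $\xi_0=fe$, where $f$ is smooth, equals $1$ for $|z|\le\frac12$, and vanishes for $|z|\ge\frac34$. By (3.1), with constants independent of large $\lambda$,
$$\langle\mathcal H_Q\xi_0,\xi_0\rangle\lesssim\lambda^{-2},\qquad\|\xi_0\|^2\gtrsim\lambda^{-2}\log\lambda.$$
Fix $\lambda$ so large that $\langle(\mathcal H_Q-\frac14)\xi_0,\xi_0\rangle=-\kappa<0$.

**Step 2: A second conservation law.** Let $\mathfrak m$ be a positive multiple of $|Z_2|^2/(|Z_0|^2+|Z_1|^2+|Z_2|^2)$. It is the moment map for the rotation of $Z_2$, so $J\nabla\mathfrak m$ is a Killing field. For a classical solution,
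$$\frac d{dt}\int\mathfrak m(u)=-\langle J\nabla\mathfrak m,\tau(u)\rangle=\langle\nabla_{\partial_ju}(J\nabla\mathfrak m),\partial^ju\rangle=0.$$
In the notation of Lemma 3.1, we normalize $\mathfrak m$ so that $\mathfrak m(u)=|\xi^{\rm nor}|^2+O(|v|^3)$. Here $\xi^{\rm nor}$ is the component of $\xi$ normal to the line. Then
$$\mathcal I(u)=2(E(u)-E(Q))-\tfrac14\int\mathfrak m(u)$$
is conserved.

**Step 3: Conclusion.** Take $u_0=\Pi(Q+\delta\xi_0)$ with $\delta$ small. Lemma 3.1 gives $\mathcal I(u_0)=-\kappa\delta^2+O(\delta^3)$. By Theorem 1.2(1), $\|u(t)-Q\|_{H^1}\lesssim\delta$ for all $t$.

The diamagnetic inequality gives $\mathcal H_Q\ge\frac14-C|\nabla Q|^2$. Using Lemma 3.1 again,
$$\mathcal I(u(t))\ge-C\int|\nabla Q|^2|u(t)-Q|^2-C\delta^3.$$
Hence $\int|\nabla Q|^2|u(t)-Q|^2\gtrsim\delta^2$ for all $t$. Since $\nabla Q\to0$ at infinity and $\|u(t)-Q\|\lesssim\delta$, there is a fixed ball $\Omega$ with $\|u(t)-Q\|_{L^2(\Omega)}\gtrsim\delta$ for all $t$. ∎
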